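\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pb}{Problem}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\DeclareMathOperator{\HS}{HS}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\bE}{\mathbb E}
\newcommand{\bC}{\mathbb C}

\title[The order of the quantum satisfiability threshold]
{The order of the quantum satisfiability threshold via inverse systems
of general multilinear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13D40, 81P68; Secondary: 05C80, 05D40}
\keywords{general multilinear forms, inverse systems, Hilbert series,
random quantum satisfiability, local lemma}

\begin{document}
\begin{abstract}
  We study the inverse system of an ideal generated by general
  multilinear forms with random supports, and deduce that the
  satisfiability threshold for random quantum $k$-SAT has order
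  $2^k/k^2$. Up to an absolute constant, this closes the gap between the
  lower bound of Ambainis, Kempe, and Sattath and the upper bound of
  Bravyi, Moore, and Russell.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 2$ and $k\ge 3$ be integers, and let $R$ be the polynomial ring
over $\bC$ in $n$ groups of variables $x_{v,1},\dots,x_{v,d}$, where
$v\in[n]=\{1,\dots,n\}$. Call a form \emph{multilinear on}
$S\subseteq[n]$ if it is linear in each group indexed by $S$ and involves
no other variables. Given $\alpha>0$, choose $m=\lfloor\alpha n\rfloor$
subsets $S_1,\dots,S_m$ of size $k$ independently and uniformly at random,
let $f_i$ be a general multilinear form on $S_i$, and put
\[
  A=R/\langle f_1,f_2,\dots,f_m\rangle .
\]
We ask whether the component $A_{\mathbf 1}$ of multidegree $(1,\dots,1)$
vanishes.

In commutative algebra, this is a sparse multigraded relative of
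Fr\"oberg's problem on the Hilbert series of general forms \cite{F}. In
quantum information theory it is known as \emph{random quantum $k$-SAT}.
There, each group of variables is a particle with $d$ states, a qubit when
$d=2$, and each $f_i$ is a constraint of rank one on $k$ particles. The
states that satisfy all the constraints form the dual of $A_{\mathbf 1}$.
We therefore call the system \emph{satisfiable} if $A_{\mathbf 1}\neq0$.

Let $\alpha_-(k,d)$ be the supremum of the $\alpha$ for which the
probability of satisfiability tends to one as $n\to\infty$, and let
$\alpha_+(k,d)$ be the infimum of those for which it tends to zero.

Quantum $k$-SAT was introduced by Bravyi \cite{B}. The random model for
qubits is due to Laumann, Moessner, Scardicchio, and Sondhi \cite{LMSS},
who solved the case $k=2$. Specializing the $f_i$ to monomials gives
classical $k$-SAT, whose threshold is $2^k\ln2-O(k)$ by the work of
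Achlioptas and Peres \cite{AP}. Bravyi, Moore, and Russell \cite{BMR}
showed that the quantum threshold is smaller by at least a constant factor,
and Ambainis, Kempe, and Sattath \cite{AKS} obtained a lower bound from
their quantum Lov\'asz local lemma. For large $k$, these results read
\[
  \frac{2^k}{12ek^2}\le\alpha_-(k,2)\le\alpha_+(k,2)\le(b+o(1))2^k,
  \qquad b\approx0.573,
\]
and they leave the following question open.

\begin{pb}\label{pb}
  What is the order of the satisfiability threshold for random quantum
  $k$-SAT? In particular, is it of the same order as the classical one?
\end{pb}

Later, Sattath, Morampudi, Laumann, and Moessner \cite{SMLM} extended
Shearer's form of the local lemma to the quantum setting, evaluated it on
random instances by the non-rigorous cavity method, and conjectured that it
is tight. He, Li, Sun, and Zhang \cite{HLSZ} proved tightness when the
dimensions of the particles, and with them the ranks of the constraints,
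may be chosen large in terms of the instance. This does not cover qubits,
and we know of no upper bound of order smaller than $2^k$ in Problem
\ref{pb}.

We settle Problem \ref{pb} by showing that the local lemma gives the
correct order, for qubits and for every other $d$.

\begin{tm}\label{thm:main}
  Let $d\ge2$ and $k\ge3$, and put $C_d=32$ if $d$ is even and $C_d=72$ if
  $d$ is odd. Then
  \[
    \Bigl(\frac1e-o(1)\Bigr)\frac{d^k}{k^2}\le\alpha_-(k,d)\le
    \alpha_+(k,d)\le C_d\,\frac{d^k}{k^2},
  \]
  where $o(1)$ tends to zero as $k\to\infty$, uniformly in $d$. In
  particular, the threshold for qubits has order $2^k/k^2$.
\end{tm}

The upper bound is the main contribution. We do not determine the exact
constant, nor whether $\alpha_-=\alpha_+$.

Our approach has some resemblance to the classification by Boij and Lundqvist
\cite{BL} of the Weak Lefschetz property for almost complete intersections
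generated by powers of general linear forms. They replace a rank
computation by the study of a single number, the top degree of an inverse
system. They reach that degree with products of forms, and compare it with
the shape of the Hilbert function of a monomial complete intersection. We
also use an inverse system, although none of their theorems is needed. Our inverse
system has no useful grading at first, so we give it one by a degeneration.
We then follow a weighted version of its top degree as it moves past the
peak of the ambient Hilbert function, which for $d=2$ is that of a monomial
complete intersection. Almost all of the forms are spent near this peak.

Section \ref{sec:prel} fixes notation and recalls the inequalities that we
need. The degeneration is constructed in Section \ref{sec:deg}, and in
Section \ref{sec:upper} we estimate how many forms it takes to make the
degenerate space vanish. In Section \ref{sec:lower} we construct elements
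of the inverse system as products, which gives the lower bound and
completes the proof.

\section{Preliminaries}\label{sec:prel}

Let $x_{v,a}$ act as $\partial/\partial X_{v,a}$ on the dual polynomial
ring $\bC[X_{v,a}]$, and write $f\circ F$ for the action. By Macaulay
duality,
\begin{equation}\label{eq:inverse}
  \dim A_{\mathbf 1}=\dim\{F\text{ multilinear on }[n]\mid
  f_1\circ F=\dots=f_m\circ F=0\}.
\end{equation}
The dual forms that are multilinear on $[n]$ constitute the space
$(\bC^d)^{\otimes n}$. If $\phi_i\in(\bC^d)^{\otimes S_i}$ is the conjugate
of the coefficient vector of $f_i$, then $f_i\circ F=0$ says that $F$ is
annihilated by the projection onto $\phi_i$ in the factors indexed by
$S_i$. This is the usual formulation of quantum $k$-SAT.

For fixed $S_1,\dots,S_m$, the dimension in (\ref{eq:inverse}) attains its
minimum on a non-empty Zariski open set of coefficients. Thus general
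forms, and almost surely also forms with uniformly random unit coefficient
vectors, give the minimum. An upper bound can therefore be proved by a
single example.

For a word $w\in[d]^n$, put $X^w=\prod_vX_{v,w_v}$, and use the same
notation for words indexed by a subset of $[n]$. For $\cF\subseteq[d]^n$,
let $\langle\cF\rangle$ be the span of the monomials $X^w$ with $w\in\cF$.
Let $\pi_S$ be the map that deletes the letters in the positions $S$. The
non-empty fibres of its restriction to $\cF$ are called the
\emph{$S$-fibres} of $\cF$.

Shearer's inequality \cite{CGFS} states that if the sets $B_1,\dots,B_r$
cover each position of a random word $W$ at least $s$ times, then the
entropies satisfy $sH(W)\le\sum_iH(W|_{B_i})$. Apply it to a uniform
element of a non-empty set $\cG\subseteq[d]^N$ and to the complements of
all $l$-subsets of $[N]$. For a uniformly random $l$-subset $S$, this gives
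$\bE\ln|\pi_S\cG|\ge(1-l/N)\ln|\cG|$, and hence
\begin{equation}\label{eq:shearer}
  \bE\,|\pi_S\cG|\ge|\cG|^{1-l/N}.
\end{equation}

We also use the Chernoff bound, the bounded differences inequality, and the
following form of Azuma's inequality, for all of which we refer to
\cite{M}. If $\xi_1,\dots,\xi_m\in[0,B]$ is an adapted sequence of random
variables, and each has conditional mean at least $\mu$ given the past,
then
\begin{equation}\label{eq:azuma}
  \Pr(\xi_1+\dots+\xi_m\le m\mu-y)\le e^{-y^2/(2mB^2)}
  \qquad\text{for } y>0 .
\end{equation}

\section{The Hilbert series of a degenerate inverse system}\label{sec:deg}

Call the letters $1,\dots,\lfloor d/2\rfloor$ \emph{heavy} and the others
\emph{light}, and let
\[
  p=\frac{\lfloor d/2\rfloor}{d},\qquad\text{so that}\quad
  \frac13\le p\le\frac12 .
\]
The \emph{degree} of a word is its number of heavy letters. We write
$\cF_j$ for the set of words of degree $j$ in $\cF$, and define the Hilbert
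series
\[
  \HS(\cF,t)=\sum_j|\cF_j|\,t^j .
\]
The series of $[d]^n$ is $d^n(1-p+pt)^n$, and its coefficients peak at
about degree $pn$. For $d=2$ it is the Hilbert series $(1+t)^n$ of the
complete intersection defined by the squares of $n$ variables.

For each $k$-subset $S$, fix a list $z_0,z_1,z_2,\dots$ of the words in
$[d]^S$ in order of non-increasing degree. Let $\cF^S$ be obtained from
$\cF$ by removing, from each $S$-fibre, the word whose restriction to $S$
comes first in the list. This word has maximal degree in its fibre. We
write $\cF^{S_1\cdots S_m}$ for the result of applying the operation
successively with $S_1,\dots,S_m$.

Specializing a form to one monomial affects only the fibres that contain
that monomial. The next proposition shows that a general form can be made
to affect every fibre. Its proof is the usual passage to an initial space,
carried out for one form at a time.

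\begin{prop}\label{prop:deg}
  Let $\cF\subseteq[d]^n$, let $S_1,\dots,S_m$ be $k$-subsets of $[n]$,
  and let $f_i$ be a general multilinear form on $S_i$. Then
  \[
    \dim\{F\in\langle\cF\rangle\mid f_1\circ F=\dots=f_m\circ F=0\}
    \le|\cF^{S_1\cdots S_m}| .
  \]
\end{prop}

\begin{proof}
  It suffices to find one choice of forms for which the inequality holds.
  We use induction on $m$, the case $m=0$ being clear. Put $S=S_1$, and
  choose $f_2,\dots,f_m$ such that their common kernel on
  $\langle\cF^S\rangle$ has dimension at most $|\cF^{S_1\cdots S_m}|$. For
  $\varepsilon\neq0$, let
  \[
    f_1=\sum_i\varepsilon^ix^{z_i}.
  \]
  If $i(w)$ denotes the index of the restriction of $w$ to $S$, then
  $f_1\circ X^w=\varepsilon^{i(w)}X^{\pi_Sw}$. Let $w_\Phi$ be the word
  removed from the $S$-fibre $\Phi$. A form $F=\sum_{w\in\cF}c_wX^w$ is
  annihilated by $f_1$ if and only if
  \begin{equation}\label{eq:fibre}
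    \sum_{w\in\Phi}\varepsilon^{i(w)-i(w_\Phi)}c_w=0
    \qquad\text{for every $S$-fibre $\Phi$ of $\cF$}.
  \end{equation}
  Together with $f_2\circ F=\dots=f_m\circ F=0$, this is a linear system in
  the $c_w$ whose coefficients are polynomials in $\varepsilon$. At
  $\varepsilon=0$, the equations (\ref{eq:fibre}) become $c_{w_\Phi}=0$,
  which says that $F\in\langle\cF^S\rangle$. The solution space at
  $\varepsilon=0$ thus has dimension at most $|\cF^{S_1\cdots S_m}|$. For
  all but finitely many $\varepsilon$, the rank of the system is at least
  its rank at $\varepsilon=0$, and the inequality follows.
\end{proof}

The degree of $\HS(\cF,t)$ changes too rarely to be followed from one step
to the next. We use $\log_2\HS(\cF,2)$ instead. It differs by at most
$\log_2(n+1)$ from $\max_j(j+\log_2|\cF_j|)$, so it is a top degree in
which each component is weighted by its size.

\begin{lm}\label{lm:drop}
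  For every $\cF\subseteq[d]^n$ and every $k$-subset $S$,
  \[
    \HS(\cF,2)-\HS(\cF^S,2)\ge\frac12\sum_j2^j|\pi_S\cF_j| .
  \]
\end{lm}

\begin{proof}
  The number $|\pi_S\cF_j|$ counts the $S$-fibres of $\cF$ that contain a
  word of degree $j$. A fibre of maximal degree $J$ contributes $2^J$ to
  the left-hand side, and at most $\frac12(1+2+\dots+2^J)<2^J$ to the
  right-hand side.
\end{proof}

\section{An upper bound for the number of forms in a satisfiable system}
\label{sec:upper}

In this section $d$ and $k$ are fixed and $n\to\infty$. All error terms
depend only on $n$, $d$, and $k$. In particular, they are uniform in the
sets of words considered.

By Lemma \ref{lm:drop}, we need lower bounds for projections of sets of
words of one degree. Deleting $h$ positions from an arbitrary set of words
can divide its size by $d^h$. For words of one degree we do better by a
factor of order $h$, because the projection spreads over $h+1$ different
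degrees. The averaging is of the kind used in Lubell's proof of Sperner's
theorem \cite{L}.

\begin{lm}\label{lm:slice}
  Let $\cG\subseteq[d]^n$ consist of words of degree $j=\beta n$, let
  $1\le h\le k$, and let $S$ be a uniformly random $h$-subset of $[n]$.
  Then
  \[
    \bE\,|\pi_S\cG|\ge(1-o(1))\,\frac{p(h+1)}{d^h}\,
    2^{2ph|\beta-p|}\,|\cG| .
  \]
\end{lm}

\begin{proof}
  List $S$ in a uniformly random order $v_1,\dots,v_h$. For $0\le a\le h$,
  let $\cG(a)$ consist of the words in $\cG$ that are heavy at
  $v_1,\dots,v_a$ and light at $v_{a+1},\dots,v_h$. The words in
  $\pi_S\cG(a)$ have degree $j-a$, so these $h+1$ sets are disjoint.
  Moreover, the fibres of $\pi_S$ on $\cG(a)$ have at most
  $(pd)^a((1-p)d)^{h-a}$ elements.

  A given word of $\cG$ lies in $\cG(a)$ with probability at least
  $\beta^a(1-\beta)^{h-a}-h^2/n$, as one sees by comparing sampling with
  and without replacement. With $\lambda=\beta/p$ and
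  $\mu=(1-\beta)/(1-p)$, we obtain
  \begin{equation}\label{eq:types}
    \bE\,|\pi_S\cG|\ge\frac{|\cG|}{d^h}
    \Bigl(\sum_{a=0}^h\lambda^a\mu^{h-a}-O(1/n)\Bigr).
  \end{equation}
  Now
  \[
    \sum_{a=0}^h\lambda^a\mu^{h-a}=(h+1)\int_0^1g(y)^h\,dy,
    \qquad\text{where } g(y)=y\lambda+(1-y)\mu .
  \]
  The affine function $g$ is non-negative on $[0,1]$ and satisfies
  $g(p)=1$. Its slope is $(\beta-p)/(p(1-p))$, of absolute value at least
  $4|\beta-p|$. Restrict the integral to $[p,2p]$ if $\beta\ge p$, and to
  $[0,p]$ otherwise. On this interval the mean of $g$ is at least
  $1+2p|\beta-p|$. By convexity, and since $1+y\ge2^y$ for $0\le y\le1$,
  \[
    \int_0^1g(y)^h\,dy\ge p\,(1+2p|\beta-p|)^h\ge p\,2^{2ph|\beta-p|}.
  \]
  This bound is at least $p$, so the error term in (\ref{eq:types}) can be
  absorbed in a factor $1-o(1)$.
\end{proof}

Lemma \ref{lm:slice} improves as the degree moves away from $pn$, while
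(\ref{eq:shearer}) improves as the set gets smaller. We use each of them on
half of the positions. Put
\[
  h=\lceil k/2\rceil,\qquad l=\lfloor k/2\rfloor,\qquad
  \rho(u)=\frac{p(h+1)}{2d^k}\,2^{2pl|u|},
\]
and for non-empty $\cF\subseteq[d]^n$, let
\[
  u(\cF)=\frac1n\log_2\HS(\cF,2)-\log_2d-p .
\]
Thus $u(\cF)$ compares the weighted top degree of $\cF$ with that of the
largest homogeneous component of $[d]^n$.

\begin{prop}\label{prop:drift}
  Let $\cF\subseteq[d]^n$ be non-empty, and let $S$ be a uniformly random
  $k$-subset of $[n]$. Then
  \[
    \bE\Bigl(1-\frac{\HS(\cF^S,2)}{\HS(\cF,2)}\Bigr)
    \ge(1-o(1))\,\rho(u(\cF)).
  \]
\end{prop}

\begin{proof}
  Consider first a non-empty component $\cF_j$. Write $j=\beta n$ and
  $|\cF_j|=d^n2^{-\sigma n}$, so that $0\le\sigma\le\log_2d$ and
  $u(\cF_j)=\beta-p-\sigma$. Choose $S$ as the union of a uniform
  $h$-subset $S'$ and a uniform $l$-subset of the complement of $S'$.
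  Applying (\ref{eq:shearer}) to $\pi_{S'}\cF_j$, which has at most
  $|\cF_j|$ elements, we get
  \[
    \bE\bigl(|\pi_S\cF_j|\bigm|S'\bigr)
    \ge|\pi_{S'}\cF_j|\cdot|\cF_j|^{-l/(n-h)}
    \ge(1-o(1))\,d^{-l}2^{l\sigma}\,|\pi_{S'}\cF_j| .
  \]
  We average over $S'$ by Lemma \ref{lm:slice}. Since $h\ge l$ and
  $2p\le1$, we have
  \[
    2ph|\beta-p|+l\sigma\ge2pl(|\beta-p|+\sigma)\ge2pl\,|u(\cF_j)|,
  \]
  and therefore
  \begin{equation}\label{eq:level}
    \bE\,|\pi_S\cF_j|\ge(1-o(1))\cdot2\rho(u(\cF_j))\,|\cF_j| .
  \end{equation}

  Now keep only the degrees $j$ with $2^j|\cF_j|\ge\HS(\cF,2)/n^2$. They
  account for all but a fraction $(n+1)/n^2$ of $\HS(\cF,2)$. Each of them
  satisfies $|u(\cF_j)-u(\cF)|\le2(\log_2n)/n$, so that
  $\rho(u(\cF_j))\ge(1-o(1))\rho(u(\cF))$. Inserting (\ref{eq:level}) for
  these degrees into Lemma \ref{lm:drop} gives the result.
\end{proof}

The rate $\rho$ is of order $k/d^k$ on an interval of length of order
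$1/k$, and it grows exponentially outside that interval. These are the two
factors of $k$ in the following bound.

\begin{tm}\label{thm:upper}
  Suppose that
  \[
    \alpha>\alpha^*=\frac{2d^k}{p^2(h+1)l}.
  \]
  Then there is a $\gamma>0$ such that, for all large $n$, the probability
  that $A_{\mathbf 1}\neq0$ is at most $e^{-\gamma n}$.
\end{tm}

\begin{proof}
  Direct integration shows that
  \[
    \alpha^*=\ln2\int_{-\infty}^{\infty}\frac{du}{\rho(u)} .
  \]
  Let $\cF^{(0)}=[d]^n$ and $\cF^{(i)}=(\cF^{(i-1)})^{S_i}$. By
  (\ref{eq:inverse}) and Proposition \ref{prop:deg}, it is enough to bound
  the probability that $\cF^{(m)}$ is non-empty.

  Write $u_i=u(\cF^{(i)})$ whenever $\cF^{(i)}\neq\emptyset$. If
  $\cF^{(i-1)}\neq\emptyset$, put
  \[
    D_i=1-\frac{\HS(\cF^{(i)},2)}{\HS(\cF^{(i-1)},2)}\in[0,1]
    \qquad\text{and}\qquad \xi_i=\frac{D_i}{\rho(u_{i-1})},
  \]
  and otherwise put $\xi_i=1$. Then $0\le\xi_i\le\max\{1,1/\rho(0)\}$, a
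  bound independent of $n$. Since $S_i$ is independent of the earlier sets,
  Proposition \ref{prop:drift} shows that the mean of $\xi_i$ given
  $S_1,\dots,S_{i-1}$ is at least $1-o(1)$. Fix $\alpha'$ with
  $\alpha^*<\alpha'<\alpha$. By (\ref{eq:azuma}), there is a $\gamma>0$
  such that for large $n$,
  \begin{equation}\label{eq:sum}
    \xi_1+\dots+\xi_m\ge\alpha'n
  \end{equation}
  holds with probability at least $1-e^{-\gamma n}$.

  Suppose that $\cF^{(m)}\neq\emptyset$. For $1\le i\le m$ we then have
  \[
    u_i=u_{i-1}+\frac1n\log_2(1-D_i)\le u_{i-1}-\frac{D_i}{n\ln2},
  \]
  so the intervals $J_i=(u_{i-1}-D_i/(n\ln2),\,u_{i-1}]$ are pairwise
  disjoint. On $J_i$ we have $\rho(u)\le e^{l/n}\rho(u_{i-1})$, and hence
  \[
    \sum_{i=1}^m\xi_i\le e^{l/n}\,n\ln2\sum_{i=1}^m
    \int_{J_i}\frac{du}{\rho(u)}\le e^{l/n}\alpha^*n .
  \]
  For large $n$ this is incompatible with (\ref{eq:sum}), which proves the
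  theorem.
\end{proof}

\section{Products of forms, the lower bound, and the proof of Theorem
\ref{thm:main}}\label{sec:lower}

It remains to find a non-zero element of the inverse system when $\alpha$
is small. It will be a product $FG$, where $F$ is a product of linear forms
that takes care of the vertices lying in unusually many sets, and $G$ is
provided by the local lemma. This division is due to Ambainis, Kempe, and
Sattath \cite{AKS}. We choose it more carefully in order to remove the
factor $12$ from their bound.

The first lemma is a version of the quantum local lemma \cite{AKS,SMLM}. We
include the proof, which is short in terms of inverse systems.

\begin{lm}\label{lm:local}
  Let $g_1,\dots,g_r$ be multilinear forms on non-empty subsets
  $E_1,\dots,E_r$ of $V\subseteq[n]$. Suppose that $t>0$ and
  \[
    \sum_{i\colon v\in E_i}t^{|E_i|-1}\le d-\frac1t
    \qquad\text{for all }v\in V.
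  \]
  Then there is a non-zero dual form $G$, multilinear on $V$, that is
  annihilated by all the $g_i$.
\end{lm}

\begin{proof}
  For $U\subseteq V$, let $M(U)$ be the space of dual forms that are
  multilinear on $U$ and annihilated by all $g_i$ with $E_i\subseteq U$.
  Let $Z(U)=\dim M(U)$. Since $Z(\emptyset)=1$, it suffices to show that
  $Z(U\setminus\{v\})\le tZ(U)$ for $v\in U$. We do this by induction on
  $|U|$.

  Put $U'=U\setminus\{v\}$. The forms $g_i$ with $v\in E_i\subseteq U$
  define a map
  \[
    \langle X_{v,1},\dots,X_{v,d}\rangle\otimes M(U')\longrightarrow
    \bigoplus_{i\colon v\in E_i\subseteq U}M(U\setminus E_i),
  \]
  because the actions of the forms commute. Its kernel is $M(U)$. By
  induction, $Z(U\setminus E_i)\le t^{|E_i|-1}Z(U')$, and therefore
  \[
    Z(U)\ge\Bigl(d-\sum_{i\colon v\in E_i}t^{|E_i|-1}\Bigr)Z(U')
    \ge\frac{Z(U')}{t}.\qedhere
  \]
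\end{proof}

In the next lemma, the sets $S_i$ are counted with multiplicity.

\begin{lm}\label{lm:core}
  Let $0<c<c'$ and $\alpha=cd^k/k^2$. If $k$ is large enough in terms of
  $c$ and $c'$, then with probability tending to one as $n\to\infty$ there
  is a set $T\subseteq[n]$ with the following properties.
  \begin{enumerate}
  \item Each $S_i$ is contained in $T$ or has at most one element in $T$.
  \item Each $v\notin T$ lies in at most $c'd^k/k$ of the sets $S_i$, and
    at most one of these meets $T$.
  \item For every non-empty collection of sets $S_i$ contained in $T$, some
    vertex lies in exactly one member of the collection.
  \end{enumerate}
\end{lm}

\begin{proof}
  Let $\nu(T)$ be the number of $i$ with $S_i\subseteq T$, and put
  $\delta=(2e^k\alpha k)^{-4}$, which is less than one for large $k$. We
  claim that, with probability tending to one,
  \begin{equation}\label{eq:sparse}
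    (k-5/4)\,\nu(T)\le|T|\qquad\text{whenever }|T|\le\delta n .
  \end{equation}
  For $1\le s\le\delta n$, let $r=\lfloor s/(k-5/4)\rfloor+1$. The
  probability that (\ref{eq:sparse}) fails for a set of size $s$ is at most
  \[
    \binom ns\binom mr\Bigl(\frac sn\Bigr)^{kr}
    \le\Bigl(\frac{en}s\Bigr)^{(k-5/4)r}\Bigl(\frac{e\alpha kn}s\Bigr)^r
    \Bigl(\frac sn\Bigr)^{kr}
    \le\Bigl(e^k\alpha k\Bigl(\frac sn\Bigr)^{1/4}\Bigr)^r .
  \]
  This is at most $2^{-s/k}$, and for fixed $s$ it tends to zero. The sum
  over $s$ thus tends to zero by dominated convergence, proving the claim.

  Let $T_0$ be the set of vertices that lie in more than $c'd^k/k$ of the
  sets. The number of sets through a given vertex is binomial with mean at
  most $cd^k/k$. By the Chernoff bound, the vertex belongs to $T_0$ with
  probability at most $\exp(-c''d^k/k)$, where $c''>0$ depends only on $c$
  and $c'$. Since $\ln(10k/\delta)=O(k\ln d)$, this probability is at most
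  $\delta/(10k)$ for large $k$, uniformly in $d$. Changing one $S_i$
  changes $|T_0|$ by at most $k$, so the bounded differences inequality
  gives $|T_0|\le\delta n/(5k)$ with probability tending to one. From now
  on we assume this bound and (\ref{eq:sparse}).

  Start with $T=T_0$ and apply the following two rules for as long as
  possible. If some $S_i\not\subseteq T$ has at least two elements in $T$,
  add its elements to $T$. If some $v\notin T$ lies in two sets that both
  meet $T$, add the elements of both sets to $T$. The first rule adds at
  most $k-2$ vertices and increases $\nu(T)$ by at least one. The second
  adds at most $2k-3$ vertices and increases $\nu(T)$ by at least two.
  Hence at every stage
  \[
    |T|\le|T_0|+(k-3/2)\,\nu(T).
  \]
  As long as $|T|\le\delta n$, this and (\ref{eq:sparse}) give
  $|T|\le(4k-5)|T_0|\le4\delta n/5$. Each step adds fewer than $2k$
  vertices, so for large $n$ the size of $T$ never exceeds $\delta n$.

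  The final set $T$ satisfies (1) and (2) by construction. If (3) failed
  for a collection of $r$ sets, their union would have at most
  $kr/2<(k-5/4)r$ elements, contradicting (\ref{eq:sparse}).
\end{proof}

\begin{tm}\label{thm:lower}
  Let $0<c<1/e$. If $k$ is large enough in terms of $c$, and
  $\alpha\le cd^k/k^2$, then $A_{\mathbf 1}\neq0$ with probability tending
  to one as $n\to\infty$.
\end{tm}

\begin{proof}
  Removing forms preserves satisfiability, so we may assume that
  $\alpha=cd^k/k^2$. Fix $c'$ with $c<c'<1/e$, and let $T$ be as in Lemma
  \ref{lm:core}.

  By (3), the sets $S_i\subseteq T$ can be ordered so that each contains a
  vertex lying in none of the earlier ones. Going through them in this
  order, we choose non-zero linear forms
  $L_v\in\langle X_{v,1},\dots,X_{v,d}\rangle$ such that
  $f_i\circ\prod_{v\in S_i}L_v=0$. This is possible because, once the other
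  factors have been chosen, the condition is one homogeneous linear
  equation in the $d\ge2$ coefficients of the factor at the new vertex.
  Choose arbitrary non-zero $L_v$ for the remaining $v\in T$, and put
  $F=\prod_{v\in T}L_v$.

  Let $V=[n]\setminus T$. If $S_i\subseteq V$, put $g_i=f_i$. If
  $S_i\cap T=\{v\}$, let $g_i$ be the form on $S_i\setminus\{v\}$ obtained
  from $f_i$ by substituting the coefficients of $L_v$ for
  $x_{v,1},\dots,x_{v,d}$. For a dual form $G$ that is multilinear on $V$,
  the Leibniz rule gives
  \[
    f_i\circ(FG)=
    \begin{cases}
      0 & \text{if }S_i\subseteq T,\\
      F\cdot(g_i\circ G) & \text{if }S_i\subseteq V,\\
      (F/L_v)\cdot(g_i\circ G) & \text{if }S_i\cap T=\{v\},
    \end{cases}
  \]
  and by (1) there are no other cases.

  We apply Lemma \ref{lm:local} to the $g_i$ with $t=(1+1/k)/d$, so that
  $d-1/t=d/(k+1)$. We have $t^{k-1}\le ed^{1-k}$ and
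  $t^{k-2}\le ed^{2-k}$. By (2), the sum in Lemma \ref{lm:local} is at most
  \[
    \frac{c'd^k}{k}\,t^{k-1}+t^{k-2}
    \le d\Bigl(\frac{ec'}k+e\,2^{1-k}\Bigr).
  \]
  Since $ec'<1$, this is at most $d/(k+1)$ for large $k$. We obtain a
  non-zero $G$ annihilated by all the $g_i$. The product $FG$ is then
  non-zero, multilinear on $[n]$, and annihilated by all the $f_i$, so
  $A_{\mathbf 1}\neq0$ by (\ref{eq:inverse}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  The lower bound is Theorem \ref{thm:lower}, and the middle inequality
  holds because the probability of satisfiability is non-increasing in
  $\alpha$. For the upper bound, note that
  $(\lceil k/2\rceil+1)\lfloor k/2\rfloor>k^2/4$. Theorem \ref{thm:upper}
  therefore gives
  \[
    \alpha_+(k,d)\le\alpha^*<\frac{8}{p^2}\cdot\frac{d^k}{k^2}.
  \]
  The constant $8/p^2$ equals $32$ when $d$ is even, and it is at most $72$
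  when $d$ is odd.
\end{proof}

\begin{thebibliography}{SMLM16}

\bibitem[AP04]{AP} Dimitris Achlioptas and Yuval Peres, {\em The threshold
    for random $k$-SAT is $2^k\log2-O(k)$}, J. Amer. Math. Soc. 17 (2004),
  947--973.

\bibitem[AKS12]{AKS} Andris Ambainis, Julia Kempe, and Or Sattath, {\em A
    quantum Lov\'asz local lemma}, J. ACM 59, no. 5 (2012), Article 24.

\bibitem[BL23]{BL} Mats Boij and Samuel Lundqvist, {\em A classification of
    the weak Lefschetz property for almost complete intersections generated
    by uniform powers of general linear forms}, Algebra Number Theory 17
  (2023), 111--126.

\bibitem[Bra06]{B} Sergey Bravyi, {\em Efficient algorithm for a quantum
    analogue of 2-SAT}, arXiv quant-ph/0602108.

\bibitem[BMR10]{BMR} Sergey Bravyi, Cristopher Moore, and Alexander
  Russell, {\em Bounds on the quantum satisfiability threshold},
  Innovations in Computer Science (2010), 482--489.

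\bibitem[CGFS86]{CGFS} Fan R. K. Chung, Ronald L. Graham, Peter Frankl, and
  James B. Shearer, {\em Some intersection theorems for ordered sets and
    graphs}, J. Combin. Theory Ser. A 43 (1986), 23--37.

\bibitem[Fr\"o85]{F} Ralf Fr\"oberg, {\em An inequality for Hilbert series
    of graded algebras}, Math. Scand. 56 (1985), 117--144.

\bibitem[HLSZ19]{HLSZ} Kun He, Qian Li, Xiaoming Sun, and Jiapeng Zhang,
  {\em Quantum Lov\'asz local lemma: Shearer's bound is tight}, Proc. 51st
  ACM Symposium on Theory of Computing (2019), 461--472.

\bibitem[LMSS10]{LMSS} Chris R. Laumann, Roderich Moessner, Antonello
  Scardicchio, and Shivaji L. Sondhi, {\em Phase transitions and random
    quantum satisfiability}, Quantum Inf. Comput. 10 (2010), 1--15.

\bibitem[Lub66]{L} David Lubell, {\em A short proof of Sperner's lemma},
  J. Combin. Theory 1 (1966), 299.

\bibitem[McD89]{M} Colin McDiarmid, {\em On the method of bounded
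    differences}, Surveys in Combinatorics, London Math. Soc. Lecture Note
  Ser. 141, Cambridge Univ. Press (1989), 148--188.

\bibitem[SMLM16]{SMLM} Or Sattath, Siddhardh C. Morampudi, Chris R.
  Laumann, and Roderich Moessner, {\em When a local Hamiltonian must be
    frustration-free}, Proc. Natl. Acad. Sci. USA 113 (2016), 6433--6437.

\end{thebibliography}
\end{document}
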